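\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,shuffle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathfrak H}
\newcommand{\sh}{\shuffle}
\newcommand{\bu}{\mathbf u}
\newcommand{\ed}[1]{\langle #1\rangle}
\newcommand{\uL}{\underline{\Lambda}}

\begin{document}

\title[Hoffman's relation implies the comparison theorem]{Hoffman's relation implies the full comparison theorem for multiple zeta and multiple Hurwitz zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Zhao extended the Ihara--Kaneko--Zagier comparison of the stuffle and shuffle regularizations to $\mu$-multiple Hurwitz zeta values. We prove that the comparison theorem holds for every solution of the finite double shuffle relations that satisfies Hoffman's relation. The coefficients may lie in any $\Q$-algebra, $\mu$ is arbitrary, the shifts range over a group, and poles are allowed. The theorem of Li and Zhao is a special case. For ordinary multiple zeta values, and at every level $N$, it follows that the finite double shuffle relations and Hoffman's relation generate the whole ideal of regularized double shuffle relations.
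\end{abstract}

\maketitle

\section{Introduction}

\subsection{What was known}
A divergent multiple zeta value can be regularized with the stuffle product or with the shuffle product. Ihara, Kaneko and Zagier \cite[Theorem 1]{IKZ} proved that the resulting polynomials in $T$ satisfy
\begin{equation}\label{ikz}
Z^T_\sh=\rho\circ Z^T_*,\qquad \rho(e^{TY})=e^{\gamma Y}\Gamma(1+Y)\,e^{TY}.
\end{equation}
There are versions at roots of unity \cite{Ra,AK}, for generating functions \cite{Ec}, and for Hurwitz sums with one common shift \cite{KXY}. The main theorem of Li and Zhao \cite[Theorems 1.5 and 1.7]{LZ} is \eqref{ikz} for the $\mu$-multiple Hurwitz zeta values
\[
\zeta^\mu(\mathbf k;\mathbf m)=\sum_{0\le n_1\le\dots\le n_r}\frac{\mu^r}{(n_1\mu+m_1)^{k_1}\cdots(n_r\mu+m_r)^{k_r}},\qquad m_i\in\Q_{>0},\quad \operatorname{Re}\mu>0 .
\]

Each of these theorems concerns one specific family of numbers. For an abstract solution of the finite double shuffle relations, the comparison formula is imposed as an extra axiom, as in \cite{IKZ} and \cite[\S6]{LZ}. For ordinary multiple zeta values, \cite[Theorems 2 and 3]{IKZ} show that this axiom is equivalent to an infinite sequence of families of linear relations, the derivation relations.

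The first of these families is Hoffman's relation \cite{H1}, and it has long been expected to suffice. Indeed, Hoang Ngoc Minh, Jacob, Petitot and Oussous \cite{MJPO} conjectured that the finite double shuffle relations and Hoffman's relation give all relations among multiple zeta values. The evidence is computational: see \cite{KNT} for weights up to $20$, and also \cite{Ma}. I know of no previous proof, in general weight, that these relations imply the regularized ones. We prove this implication, in a setting wide enough to contain the theorem of Li and Zhao.

\subsection{The main theorem}
Let $R$ be a commutative $\Q$-algebra and $S$ an abelian group, the group of shifts. Let $\F_n$ be the ring of all maps
\[
S^n\longrightarrow R[[x_1,\dots,x_n]]\bigl[\,l^{-1}: l\ne0\text{ a rational linear form in the }x_i\bigr].
\]
We write its elements as functions $f(v_1,\dots,v_n)$ of the variables $v_i=m_i+x_i$, with $m_i\in S$. Linearly independent integral linear forms can be substituted for the $v_i$. A \emph{constant} is an element of $R\subset\F_n$. It depends neither on the $x_i$ nor on the $m_i$.

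Fix $E\in\F_1$ such that
\begin{equation}\label{E}
E(-s)=-E(s),\qquad E(s)E(t)=E(s+t)\bigl(E(s)+E(t)\bigr).
\end{equation}
The two examples we need are:
\begin{itemize}
\item[(H)] $S$ is a subgroup of $\Q$, $\mu\in R$, and $E(v)=\mu/v$. This is the Hurwitz case.
\item[(N)] $S=\Z/N\Z$ and $E(m+x)=-\delta_{m,0}/x$. This is the case of multiple zeta values of level $N$ \cite{YZ}. Ordinary multiple zeta values have $N=1$.
\end{itemize}

A \emph{mould} is a sequence $P=(P_n)_{n\ge0}$ with $P_n\in\F_n$. We view it as a function on words in independent variables, extended linearly. Define the stuffle product of such words, with the empty word as unit, by
\[
wa*w'b=(w*w'b)a+(wa*w')b+E(a-b)\bigl\{(w*w')a-(w*w')b\bigr\}.
\]
A mould $A$ is a \emph{stuffle character} if $A_0=1$ and $A(w*w')=A(w)A(w')$. Put
\[
P\ed{u_1,\dots,u_n}=P(u_1,u_1+u_2,\dots,u_1+\dots+u_n).
\]
A mould $B$ is a \emph{shuffle character} if $B_0=1$ and $B\ed{\bu\sh\bu'}=B\ed{\bu}B\ed{\bu'}$.

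\begin{thm}\label{main}
Let $A$ be a stuffle character and $B$ a shuffle character. Suppose that $A_1=B_1$ and that $B_n-A_n$ is independent of $v_{n-1}$ and $v_n$ for every $n\ge2$. Then there are constants $c_0=1$, $c_1=0$, $c_2,c_3,\dots\in R$ such that
\begin{equation}\label{comp}
B(v_1,\dots,v_n)=\sum_{j=0}^n c_j\,A(v_1,\dots,v_{n-j})\qquad(n\ge0).
\end{equation}
\end{thm}

Conversely, \eqref{comp} clearly implies the hypothesis. So the theorem gives a necessary and sufficient condition for a comparison formula to hold.

\subsection{The theorem in terms of words}
In case (H) or (N), let $\h$ be the free associative $R$-algebra on letters $y_{k,m}$, with $k\ge1$ and $m\in S$. Define a product $\diamond$ on the span of the letters. In case (H), identify $y_{k,m}$ with the rational function $(X+m)^{-k}$ and let $\diamond$ be $-\mu$ times the product of rational functions. In case (N), put $y_{k,m}\diamond y_{l,n}=\delta_{m,n}y_{k+l,m}$. The stuffle product on $\h$ is
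\[
wa*w'b=(w*w'b)a+(wa*w')b+(w*w')(a\diamond b).
\]
The shuffle product on $\h$ is the ordinary shuffle in letters $e$ and $e_m$ $(m\in S)$, under the identification
\[
y_{k_1,m_1}\cdots y_{k_r,m_r}=e_{m_1}e^{k_1-1}e_{m_2-m_1}e^{k_2-1}\cdots e_{m_r-m_{r-1}}e^{k_r-1}.
\]
Let $\h^0$ be spanned by $1$, the words $wy_{k,m}$ with $k\ge2$, and the differences $w(y_{1,m}-y_{1,m'})$. In case (H) these are the definitions of \cite[\S3]{LZ}, with shifts of either sign.

Put $z=y_{1,0}$. For each product, $\h^0$ is a subalgebra and $\h=\h^0[z]$ is a polynomial ring over it (see Section \ref{words}).

\begin{thm}\label{word}
Let $Z:\h^0\to R$ be an $R$-algebra homomorphism for both products (the finite double shuffle relations). Let $Z_*^T,Z_\sh^T:\h\to R[T]$ be its two multiplicative extensions with $z\mapsto T$. Suppose that Hoffman's relation holds:
\[
Z(z*w-z\sh w)=0\qquad(w\in\h^0).
\]
Then $Z^T_\sh=\rho\circ Z^T_*$, where $\rho$ is the $R$-linear map defined by
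\[
\rho(e^{TY})=\exp\Bigl(\sum_{k\ge2}\frac{(-1)^k}{k}Z(z^{\diamond k})Y^k\Bigr)e^{TY}.
\]
\end{thm}

\begin{cor}\label{ideal}
Take case \textup{(N)} with $R=\Q$, or case \textup{(H)} with $R=\Q[\mu]$. The ideal of $(\h^0,*)$ generated by
\[
w'*w-w'\sh w\qquad(w\in\h^0,\ w'\in\h^0\cup\{z\})
\]
contains every regularized double shuffle relation $\operatorname{reg}_\sh(w'*w-w'\sh w)$ with $w\in\h^0$ and $w'\in\h$. Here $\operatorname{reg}_\sh$ is the constant term in $(\h^0,\sh)[z]$.
\end{cor}

In Section \ref{LZ} we deduce the theorem of Li and Zhao from Theorem \ref{main}, for all complex shifts away from the poles. What is new is that the comparison theorem holds for all solutions, and not only for the analytic one.

\subsection{Sharpness and scope}
Hoffman's relation cannot be dropped, and the last two variables in Theorem \ref{main} cannot be replaced by the last one. Take $N=1$ and $R=\Q[\theta]/(\theta^2)$. Let $Z(y_{3,0})=\theta$, and let $Z$ vanish on every other nonempty word of $\h^0$. A product of two nonempty words of $\h^0$ has weight $\sum k_i\ge4$, so $Z$ is multiplicative for both products. But $Z(z*y_{2,0}-z\sh y_{2,0})=\theta\neq0$.

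Corollary \ref{ideal} is a statement about ideals, not about linear spans. It does not assert that these are all the relations among the actual values. The proof also uses that $S$ is a group. I make no claim about abstract functionals defined only for positive shifts. The values of Li and Zhao are covered because they are meromorphic in the shifts.

\subsection{Method and credit}
We study the first obstruction $H$ to \eqref{comp}. Section \ref{ids} derives three linear identities for $H$ in which $A$, $B$ and $E$ no longer appear. Section \ref{linear} shows that they force $H$ to be constant.

Moulds, their composition, and kernels satisfying \eqref{E} are due to \'Ecalle \cite{Ec,Ec2}. Formula \eqref{G} below is a formal version of Bouillot's reduction of multitangent functions \cite{Bo}. Hirose \cite{Hi} used that reduction to obtain an explicit parity theorem, and \eqref{parity} is an identity of the same kind. Comparing the two antipodes is a known device in the depth-graded theory, and is used without the depth grading by Ren \cite{Re}.

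\section{Operations on moulds}

A function is \emph{independent of $v$} if it is unchanged when $v$ is replaced by a new variable. It then comes from $\F_{n-1}$: clear denominators and compare the lowest coefficients in the new variable. We write $\equiv$ for equality up to an additive constant. For a word $w$, let $|w|$ be its number of letters and $\bar w$ its reversal. Let $\|\bu\|$ be the sum of the letters of $\bu$.

\subsection{Paths}
We regard $P_n$ as a translation-invariant function of a path of \emph{length} $n$, with vertices $v_0,\dots,v_n$ and edges $u_i=v_i-v_{i-1}$:
\[
P[v_0,\dots,v_n]=P(v_1-v_0,\dots,v_n-v_0)=P\ed{u_1,\dots,u_n}.
\]
Thus shuffles inside square brackets act on vertices, and shuffles inside angle brackets act on edges. The product of moulds is
\[
(PQ)[v_0,\dots,v_n]=\sum_{j=0}^nP[v_0,\dots,v_j]\,Q[v_j,\dots,v_n].
\]
Let $Y$ be the mould equal to $1$ in length one and to $0$ in other lengths. Then \eqref{comp} reads $B=A\cdot\sum c_jY^j$. Define
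\[
P^\dagger[v_0,\dots,v_n]=(-1)^nP[-v_n,\dots,-v_0],\qquad P^\vee[v_0,\dots,v_n]=(-1)^nP[v_n,\dots,v_0].
\]
Both maps reverse products, send $Y$ to $-Y$, and preserve shuffle characters.

On edge words, the product is the convolution of the shuffle Hopf algebra, and $\dagger$ is given by its antipode. So shuffle characters form a group in which $B^{-1}=B^\dagger$. For a new variable $t$, put
\[
(D_tP)\ed{\bu}=P\ed{\bu\sh t}.
\]
Then $D_t$ is a derivation, $D_tY=1$, and $D_tB=B\ed tB$ for every shuffle character $B$.

\subsection{Stuffle characters}
Equation \eqref{E} gives
\begin{equation}\label{E2}
E(c-a)E(c-b)=E(a-b)\bigl(E(c-a)-E(c-b)\bigr).
\end{equation}
So the contraction of letters $a,b$ to the formal combination $E(a-b)\cdot(a)+E(b-a)\cdot(b)$ is commutative and associative. It contracts $a_1,\dots,a_k$ to $\sum_i\prod_{j\ne i}E(a_i-a_j)\cdot(a_i)$.

For functions on words put $(M\times M')(w)=\sum_{w=w_1w_2}M(w_1)M'(w_2)$. We use two standard facts \cite{H2,HI}. They come from identities that are multilinear in the letters and hold for every commutative associative contraction.
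\begin{itemize}
\item Stuffle characters are closed under $\times$.
\item If $M$ is a stuffle character, then $M^{\times-1}(w)=(-1)^{|w|}\sum M(w')$. Here $w'$ runs over the results of cutting $\bar w$ into consecutive blocks and contracting each block.
\end{itemize}

Let $A$ be a stuffle character and $c$ a new variable. Put
\[
A_c(w)=A[c,w],\qquad A^c(w)=A^\dagger[w,c].
\]
Let $g_c(\emptyset)=1$, $g_c(b)=E(c-b)$, and $g_c(w)=0$ for $|w|\ge2$. All three are stuffle characters in $w$. For $A_c$ this is translation invariance, for $A^c$ it also uses that $E$ is odd, and for $g_c$ it is \eqref{E2}.

For a mould $P$, define
\[
P^\star[v_0,\dots,v_n]=\sum P[\text{marked vertices}]\prod_{b\text{ unmarked}}E\bigl(a(b)-b\bigr).
\]
The sum is over all ways to cut $v_0,\dots,v_n$ into consecutive blocks and to mark one vertex in each block, with $v_0$ marked. The vertex $a(b)$ is the marked vertex in the block of $b$. Note that $P_n^\star-P_n$ involves only components of $P$ of length less than $n$. Finally, put
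\[
J[v_0,\dots,v_n]=\prod_{i=1}^nE(v_0-v_i).
\]

\begin{lem}\label{star}
\textup{(a)} $J$ is a shuffle character.

\textup{(b)} $(PY)^\star=P^\star Y$. If $B$ is a shuffle character, so is $B^\star$.

\textup{(c)} If $A$ is a stuffle character and $\Theta=(A^\star)^\vee$, then $\Theta[w,c]=(g_c\times A_c)^{\times-1}(w)$.
\end{lem}

\begin{proof}
(a) For nonempty $\bu$ we have $J\ed\bu=-E(\|\bu\|)\,(JY)\ed\bu$. Let $s=\|\bu\|$ and $s'=\|\bu'\|$. Splitting the shuffles by their last letter and using induction gives
\[
J\ed{\bu\sh\bu'}=E(s+s')\bigl(E(s)+E(s')\bigr)(JY)\ed\bu\,(JY)\ed{\bu'}=J\ed\bu J\ed{\bu'}.
\]

(b) Put $L=JYJ^\dagger$. It vanishes on shuffles of two nonempty edge words, because $Y$ does and $L$ is a conjugate of $Y$ by a character. Define
\[
(P\circ L)\ed\bu=\sum_{\bu=\bu_1\cdots\bu_k,\ \bu_i\ne\emptyset}P\ed{\|\bu_1\|,\dots,\|\bu_k\|}\,L\ed{\bu_1}\cdots L\ed{\bu_k}.
\]
Since $J^\dagger[v_0,\dots,v_n]=\prod_{i<n}E(v_n-v_i)$, the definition of $P^\star$ says that $P^\star=(P\circ L)J$. Hence $(PY)^\star=(P\circ L)LJ=P^\star Y$.

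In $(B\circ L)\ed{\bu\sh\bu'}$, group the terms according to the set of letters in each block. A block with letters from both words contributes $L$ of a shuffle of nonempty words, which is $0$. The remaining terms shuffle the blocks of $\bu$ with those of $\bu'$, and they sum to $(B\circ L)\ed\bu\,(B\circ L)\ed{\bu'}$. So $B\circ L$ is a shuffle character, and by (a) so is $B^\star$.

(c) We have $\Theta[w,c]=(-1)^{|w|}A^\star[c,\bar w]$. Write $w=w_1w_2$, where $c\bar w_2$ is the first block. This block contributes $\prod_{b\in w_2}(-E(c-b))=g_c^{\times-1}(w_2)$. By the inversion formula above, the other blocks contribute $A_c^{\times-1}(w_1)$.
\end{proof}

\section{Three identities for the first obstruction}\label{ids}

We prove Theorem \ref{main} by induction on the length. By hypothesis, \eqref{comp} holds for $n\le2$ with $c_2=B_2-A_2$. Let $r\ge3$ and suppose that it holds for $n<r$.

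Put $C=\sum_{j<r}c_jY^j$, and write $\simeq$ for equality in all lengths at most $r$. Then
\[
B\simeq AC+H,
\]
where $H$ is concentrated in length $r$. Since $c_1=0$, the function $H[v_0,\dots,v_r]$ is independent of $v_{r-1}$ and $v_r$. We must show that $H$ is constant, and it is then $c_r$. Define
\begin{equation}\label{UVW}
U=H+H^\dagger,\qquad V[w,c]=U[w\sh c],\qquad \Omega=V+H^\vee-H^\dagger,\qquad W=HY+YH^\vee .
\end{equation}
The moulds $U,V,\Omega$ are concentrated in length $r$, and $W$ in length $r+1$.

\begin{prop}\label{three}
The following identities hold.
\begin{itemize}
\item[(I)] $U[w\sh w']\equiv0$ whenever $|w|,|w'|\ge2$ and $|w|+|w'|=r+1$.
\item[(II)] $(D_tW)\ed\bu=\Omega\ed\bu$ when $|\bu|=r$ and $t=-\|\bu\|$.
\item[(III)] $D_t\Omega\equiv0$.
\end{itemize}
\end{prop}

The specialization $t=-\|\bu\|$ is legitimate. Each term of a mould of the form $PYQ$ omits an edge, so it lies in the subring where the sum of all the edges is not inverted. On that subring, setting this sum to zero is a ring homomorphism.

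\begin{proof}
Put $\bar C=C(-Y)$ and
\[
f(Y)=\frac{Y}{C\bar C}=\sum_nf_nY^n .
\]
This is an odd series with $f_1=1$. Put $\Theta=(A^\star)^\vee$ and $\Psi=(B^\star)^\vee$. By Lemma \ref{star}(b), $\Psi$ is a shuffle character and
\begin{equation}\label{AB}
A\simeq BC^{-1}-H,\qquad A^\dagger\simeq\bar C^{-1}B^{-1}-H^\dagger,\qquad\Theta\simeq\bar C^{-1}\Psi-H^\vee .
\end{equation}
In particular,
\begin{equation}\label{AYT}
AY\Theta=Bf(Y)\Psi-W\qquad\text{in all lengths at most }r+1.
\end{equation}
Let $G_c$ be the stuffle character $A^c\times g_c\times A_c$, and define the odd function
\[
\Lambda(t)=A(t)-A(-t)-E(t).
\]
Then $G_c(b)=\Lambda(b-c)$ and $B\ed t+\Psi\ed t=\Lambda(t)$. The second equality gives, for every $\phi\in R[[Y]]$,
\begin{equation}\label{Dt}
D_t(B\phi\Psi)=B\phi'\Psi+\Lambda(t)\,B\phi\Psi .
\end{equation}

\medskip\noindent\emph{Step 1: proof of \textup{(I)}.}
Put $K=A^\dagger A$. By \eqref{AB},
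\[
K\simeq f(Y)/Y-U.
\]
For $w=w_1aw_2$ put $K_a(w)=A^a(w_1)A_a(w_2)$, and put $K_a(w)=0$ if $a$ does not occur in $w$. Then $K[w]=\sum_aK_a(w)$. The part of $w_1aw_2*w'$ in which the letter $a$ occurs is
\[
\sum_{w'=w_1'w_2'}(w_1*w_1')\,a\,(w_2*w_2')+\sum_{w'=w_1'bw_2'}E(a-b)\,(w_1*w_1')\,a\,(w_2*w_2').
\]
As $A^a$ and $A_a$ are characters, it follows that $K_a(w*w')=K_a(w)G_a(w')$.

Suppose that $w,w'$ are nonempty and $|w|+|w'|\le r+1$. The terms of $w*w'$ that involve a contraction have at most $r$ vertices, where $K$ is constant in each length. The two coefficients of a contraction add up to zero, so these terms contribute nothing to $K[w*w']$. Therefore
\begin{equation}\label{res}
K[w\sh w']=\sum_{a\in w}K_a(w)G_a(w')+\sum_{b\in w'}K_b(w')G_b(w).
\end{equation}
Taking $w'$ to be a single letter $c$ gives
\begin{equation}\label{G}
G_c(w)=(n+1)f_{n+1}+\sum_{a\in w}K_a(w)\Lambda(a-c)-V[w,c]\qquad(n=|w|\le r).
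\end{equation}
This also holds for $n=0$. The last term is zero for $n<r$.

Now let $|w|=n$ and $|w'|=n'$ be as in (I), so that $n,n'<r$. Substitute \eqref{G} into \eqref{res}. The terms containing $\Lambda$ are
\[
\sum_{a\in w,\ b\in w'}K_a(w)K_b(w')\bigl(\Lambda(b-a)+\Lambda(a-b)\bigr)=0.
\]
What remains is $(n'+1)f_{n'+1}K[w]+(n+1)f_{n+1}K[w']$, which is constant. This proves (I).

We record one more consequence. Apply \eqref{G} to $a*b$, which is possible because $r>2$, and use $K_a(a*b)=\Lambda(b-a)$. With $\kappa=6f_3$ we get
\[
\Lambda(a-c)\Lambda(b-c)=\kappa+\Lambda(b-a)\bigl(\Lambda(a-c)-\Lambda(b-c)\bigr).
\]
With $s=a-c$ and $t=b-a$, this is the addition formula
\begin{equation}\label{add}
\Lambda(s+t)\bigl(\Lambda(s)+\Lambda(t)\bigr)=\kappa+\Lambda(s)\Lambda(t).
\end{equation}

\medskip\noindent\emph{Step 2: a parity identity.}
For a mould $P$ with $P_0=0$, put $(\uL P)\ed\bu=\Lambda(\|\bu\|)P\ed\bu$ for nonempty $\bu$, and $(\uL P)_0=0$. By Lemma \ref{star}(c),
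\[
A^\dagger[w,c]=A^c(w)=\sum_{w=w_1w_2}G_c(w_1)\,\Theta[w_2,c].
\]
Insert \eqref{G} for $G_c(w_1)$. Its first term gives $(f'(Y)\Theta)[w,c]$, and its last term gives $-V[w,c]$. Its middle term gives
\[
\sum_{w=w'aw''}A^\dagger[w',a]\;\Lambda(a-c)\,(AY\Theta)[a,w'',c].
\]
Hence
\[
A^\dagger\simeq f'(Y)\Theta-A^\dagger\cdot\uL(AY\Theta)-V.
\]
Multiply on the left by $(A^\dagger)^{-1}\simeq B\bar C+H^\dagger$, and use \eqref{AB} and \eqref{AYT}. The result is
\begin{equation}\label{parity}
Bf'\Psi-\uL(Bf\Psi)\simeq1+\Omega .
\end{equation}

\medskip\noindent\emph{Step 3: proof of \textup{(II)}.}
On a closed path with $|w|=r$, Lemma \ref{star}(c) gives
\[
(AY\Theta)[c,w,c]=\sum_{w=w_1w_2}A_c(w_1)\Theta[w_2,c]=g_c^{\times-1}(w)=(-1)^r(JY)[c,w,c].
\]
Let $|\bu|=r$ and $t=-\|\bu\|$. Every path occurring in $\bu\sh t$ is closed. By Lemma \ref{star}(a),
\[
D_t(JY)\ed\bu=J\ed\bu+J\ed t\,(JY)\ed\bu=-\bigl(E(\|\bu\|)+E(t)\bigr)(JY)\ed\bu=0.
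\]
So $D_t(AY\Theta)\ed\bu=0$. By \eqref{AYT}, \eqref{Dt} and \eqref{parity},
\[
(D_tW)\ed\bu=(Bf'\Psi)\ed\bu-\Lambda(\|\bu\|)(Bf\Psi)\ed\bu=\Omega\ed\bu .
\]

\medskip\noindent\emph{Step 4: proof of \textup{(III)}.}
Let $1\le|\bu|\le r-1$, let $s=\|\bu\|$, and let $t$ be a new variable. Put $X_j=(Bf^{(j)}\Psi)\ed\bu$. Evaluating \eqref{parity} on $\bu$ gives $X_1=\Lambda(s)X_0$. Evaluating it on $\bu\sh t$, and using \eqref{Dt} and then \eqref{add}, gives
\[
(D_t\Omega)\ed\bu=X_2+\Lambda(t)X_1-\Lambda(s+t)\bigl(X_1+\Lambda(t)X_0\bigr)=X_2-\kappa X_0 .
\]
Thus $B(f''-\kappa f)\Psi$ vanishes in lengths $1,\dots,r-2$. It also vanishes in length $0$, because $f$ is odd. So $f''-\kappa f$ is divisible by $Y^{r-1}$. Its coefficient of $Y^{r-1}$ is then the length $r-1$ component of $B(f''-\kappa f)\Psi$, which is $D_t\Omega$. Hence $D_t\Omega$ is constant.
\end{proof}

\section{The obstruction is constant}\label{linear}

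The next proposition completes the proof of Theorem \ref{main}.

\begin{prop}\label{lin}
Let $H$ be a mould concentrated in length $r\ge3$ and independent of $v_{r-1}$ and $v_r$. If the moulds \eqref{UVW} satisfy \textup{(I)}, \textup{(II)} and \textup{(III)}, then $H$ is constant.
\end{prop}

\subsection{Alternal functions}
Call a function $\Phi$ of $n$ letters \emph{alternal} if $\Phi(w\sh w')\equiv0$ for all nonempty $w,w'$. Put $w^\iota=(-1)^{|w|}\bar w$. An alternal function satisfies
\begin{equation}\label{KK}
\Phi(w_1bw_2)\equiv\Phi\bigl((w_1\sh w_2^\iota)\,b\bigr)\equiv\Phi\bigl(b\,(w_1^\iota\sh w_2)\bigr),\qquad\Phi(\bar w)\equiv(-1)^{n-1}\Phi(w).
\end{equation}
Indeed, consider $\sum\Phi(w)w$, summed over all orderings of the letters, with coefficients modulo constants. It is orthogonal to all shuffles of nonempty words, so it is a Lie polynomial by Ree's theorem \cite{Reu}. It is therefore a combination of the brackets $[a_1,[a_2,\dots,[a_{n-1},b]\dots]]$, and also of their mirror images. Expanding these brackets gives the first two formulas. The third is the first with $w_1$ empty.

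\subsection{Width and symbol}
For a variable $a$, let $\Delta_a\phi=\phi-\phi|_{a\to a'}$, where $a'$ is a new variable. For functions of $v_0,\dots,v_n$, put $\Delta_{i,j}=\Delta_{v_i}\Delta_{v_j}$ if $i<j$, and $\Delta_{i,i}=\Delta_{v_i}$.

Let $P$ be a mould concentrated in length $n$, and let $0\le\ell\le n$. Say that $P$ has \emph{width at most $\ell$} if $\Delta_{i,j}P[v_0,\dots,v_n]=0$ whenever $j-i>\ell$. In that case $\phi_i=\Delta_{i,i+\ell}P$ depends only on $v_i,\dots,v_{i+\ell}$ and the primed variables, and it is translation invariant. After renumbering the variables, all the $\phi_i$ lie in one $\Q$-vector space that depends only on $\ell$. Define the \emph{symbol}
\[
\sigma(P)=\sum_{i=0}^{n-\ell}\phi_i\,\xi^i\eta^{n-\ell-i}.
\]
If $P$ is not constant and $\ell$ is minimal, then $\sigma(P)\ne0$. Clearly $\sigma(PY)=\eta\,\sigma(P)$ and $\sigma(YP)=\xi\,\sigma(P)$.

Put $\nabla=\partial/\partial\xi+\partial/\partial\eta$. A homogeneous polynomial of degree $d$ is killed by $\nabla$ exactly when it has the form $\lambda(\eta-\xi)^d$.

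\begin{lem}\label{symbol}
Let $P$ have length $n$ and width at most $\ell$, and let $w=(v_0,\dots,v_{n-1})$. For $0\le i<n-\ell$, both $\Delta_{i,i+\ell}P[w\sh c]$ and $\Delta_{i,i+\ell}(D_tP)[w]$ are equal to
\[
(i+1)\phi_{i+1}+(n-\ell-i)\phi_i .
\]
This is the coefficient of $\xi^i\eta^{n-1-\ell-i}$ in $\nabla\sigma(P)$.
\end{lem}

\begin{proof}
Inserting $c$ before $v_i$ gives $\phi_{i+1}$, and there are $i+1$ such places. Inserting it after $v_{i+\ell}$ gives $\phi_i$, and there are $n-\ell-i$ such places. Inserting it in between puts the two variables at distance $\ell+1$, and gives $0$.

Next,
\[
(D_tP)[w]=\sum_{k=0}^{n-1}P[v_0,\dots,v_k,v_k+t,\dots,v_{n-1}+t].
\]
By translation invariance, the $k$th term contributes $\phi_{i+1}$ if $k<i$, and $\phi_i$ if $k>i+\ell$. It contributes $0$ if $i<k<i+\ell$.

For $k=i$ or $k=i+\ell$, the variable $v_k$ occupies two slots, which we change one at a time. If $\ell\ge1$, changing the outer slot gives $0$ by the bound on the width. Changing the inner slot gives $\phi_{i+1}$ for $k=i$, and $\phi_i$ for $k=i+\ell$. If $\ell=0$, the single term $k=i$ gives $\phi_i+\phi_{i+1}$. In both cases the total is as stated.
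\end{proof}

\subsection{Proof of Proposition \ref{lin}}
Negating all variables preserves the hypotheses, which are linear in $H$. We may therefore assume that $H[-v_0,\dots,-v_r]=\epsilon H[v_0,\dots,v_r]$ with $\epsilon=\pm1$. Then $H^\vee=\epsilon H^\dagger$ and $U^\vee=\epsilon U$, so
\begin{equation}\label{rev}
U[\bar w]=(-1)^r\epsilon\,U[w],\qquad V[\bar w,c]=(-1)^r\epsilon\,V[w,c].
\end{equation}

The function $V[w,c]$ is alternal in $w$. Indeed, $V[w\sh w',c]=U[w\sh(w'\sh c)]$. As $|w|+|w'|=r\ge3$, we may assume $|w|\ge2$, and then (I) applies.

The mould $H^\dagger$ has the same width as $H$, and it is independent of $v_0$ and $v_1$. So, for any bound $\ell$ on their width, the symbols
\begin{equation}\label{div}
p=\sigma(H),\quad q=\sigma(H^\dagger)\qquad\text{satisfy}\qquad\eta^2\mid p,\quad\xi^2\mid q .
\end{equation}
Both have degree $d=r-\ell$. Suppose from now on that $H$ is not constant.

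\medskip\noindent\textbf{The even case, $\epsilon=1$.}
Comparing \eqref{rev} with the last formula of \eqref{KK} gives $V\equiv0$. Hence $\Omega=V\equiv0$. Take $\ell$ minimal for $H$. Then $p\ne0$, and so $d\ge2$.

Lemma \ref{symbol}, applied to $U[w\sh c]\equiv0$, gives $\nabla(p+q)=0$. Thus $p+q=\lambda(\eta-\xi)^d$. By \eqref{div}, the polynomial $\nabla p=-\nabla q$ is divisible by $\xi\eta$.

By (II), $(D_tW)[v_0,\dots,v_r]\equiv0$ at $t=v_0-v_r$. For $0<i<d$, the operator $\Delta_{i,i+\ell}$ involves neither $v_0$ nor $v_r$, so it commutes with this specialization. By Lemma \ref{symbol}, only the monomials $\xi^d$ and $\eta^d$ can occur in
\[
\nabla\sigma(W)=\nabla(\eta p+\xi q)=\lambda(\eta-\xi)^d+(\eta-\xi)\nabla p .
\]
The last summand contains neither of these monomials. Hence
\begin{equation}\label{even}
\lambda(\eta-\xi)^d+(\eta-\xi)\nabla p=\lambda\bigl(\eta^d+(-\xi)^d\bigr).
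\end{equation}
Put $(\xi,\eta)=(s-1,s)$ and integrate this polynomial identity over $0\le s\le1$:
\[
\lambda+p(0,1)-p(-1,0)=\frac{2\lambda}{d+1}.
\]
By \eqref{div}, $p(-1,0)=0$ and $p(0,1)=(p+q)(0,1)=\lambda$. So $2\lambda=2\lambda/(d+1)$, and $\lambda=0$. Now \eqref{even} gives $\nabla p=0$. Since $\eta\mid p$, we get $p=0$, a contradiction.

\medskip\noindent\textbf{The odd case, $\epsilon=-1$.}

\smallskip\noindent\emph{Step 1: $U$ is determined by $V$.} Put
\[
U'[v_0,\dots,v_r]=V[v_0,\dots,v_{r-1},v_r]+V[v_1,\dots,v_r,v_0].
\]
Evaluate $U'$ on a shuffle. Split the first summand according to the last letter, and the second according to the first letter. Since $V[w,c]$ is alternal in $w$, we get $U'[w\sh w']\equiv0$ for $|w|,|w'|\ge2$, and $U'[w\sh c]\equiv2V[w,c]$.

By (I) and the definition of $V$, the function $2U-U'$ is therefore alternal in its $r+1$ letters. By \eqref{KK}, reversal multiplies it by $(-1)^r$, up to a constant. By \eqref{rev}, reversal multiplies it by $(-1)^{r+1}$. Hence
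\begin{equation}\label{UV}
2U\equiv U'.
\end{equation}

\smallskip\noindent\emph{Step 2: $V[w,c]$ is independent of $c$.}
Consider a cyclic word in $r+1$ letters. For a letter $a$, write the cyclic word as $aw$ and put $V_a=V[w,a]$. If the cyclic word is $aw_1bw_2$, then \eqref{KK} gives
\begin{equation}\label{Va}
V_a\equiv V[(w_1\sh w_2^\iota)b,\,a],\qquad V_b\equiv V[a(w_1\sh w_2^\iota),\,b].
\end{equation}
By \eqref{UV}, $V_a+V_b\equiv2U[a(w_1\sh w_2^\iota)b]$. Now $H$ is independent of its last vertex and $H^\dagger$ of its first. So for every cyclic word and any two of its letters,
\begin{equation}\label{pair}
\Delta_a\Delta_b(V_a+V_b)=0 .
\end{equation}

For three distinct letters $a,b,c$, the operator $\Delta_a\Delta_b\Delta_c$ thus kills $V_a+V_b$, $V_a+V_c$ and $V_b+V_c$. So it kills $V_a$. Consequently $\chi=\Delta_a\Delta_bV[wb,a]$ is independent of the letters of $w$. By \eqref{Va}, for the cyclic word $aw_1bw_2$,
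\begin{equation}\label{chi}
\Delta_a\Delta_bV_a=(-1)^{|w_2|}\binom{r-1}{|w_2|}\chi .
\end{equation}

Now take the cyclic word $awbc$. By \eqref{UV},
\[
V_a+V_c\equiv2U[awbc],\qquad V_b+V_c\equiv2U[cawb].
\]
In both words, $H$ is independent of $b$ and $H^\dagger$ is independent of $a$. So $\Delta_a\Delta_b$ kills both sums. Together with \eqref{pair}, this gives $\Delta_a\Delta_bV_a=0$, and \eqref{chi} gives $\chi=0$.

By \eqref{chi} again, $\Delta_cV[w,c]$ is independent of every letter of $w$. It also vanishes when $w$ is replaced by a shuffle of two nonempty words. So it is zero. Thus $V=V_0Y$, where $V_0$ has length $r-1$ and is alternal in its $r$ vertices.

\smallskip\noindent\emph{Step 3: the contradiction.}
Take $\ell$ minimal such that both $H$ and $V_0$ have width at most $\ell$. Then $d=r-\ell\ge1$, and $q$ and $\sigma(V_0)$ are not both zero.

Since $V_0[w\sh c]\equiv0$, Lemma \ref{symbol} gives $\sigma(V_0)=\lambda(\eta-\xi)^{d-1}$. By (III) and Lemma \ref{symbol}, $\sigma(\Omega)=\lambda'(\eta-\xi)^d$. As $\Omega=V_0Y-2H^\dagger$, we get
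\[
2q=(\eta-\xi)^{d-1}\bigl(\lambda\eta-\lambda'(\eta-\xi)\bigr).
\]
Put $\eta=1$. The left side is divisible by $\xi^2$, and $(1-\xi)^{d-1}$ is invertible modulo $\xi^2$. So $\lambda=\lambda'=0$. Then $q=\sigma(V_0)=0$, a contradiction. \qed

\section{Proofs of Theorem \ref{word} and Corollary \ref{ideal}}\label{words}

Define $\partial:\h\to\h$ by $\partial1=0$ and $\partial(wy_{k,m})=\delta_{k,1}w$. It is locally nilpotent, its kernel is $\h^0$, and $\partial z=1$. It is a derivation for $\sh$, because it deletes a final letter $e_m$ and kills words ending in $e$. It is a derivation for $*$, because the coefficients of the letters $y_{1,m}$ in any product $a\diamond b$ add up to zero.

By Taylor's formula, $\h=\h^0[z]$ for each product $\bullet\in\{*,\sh\}$, with $\partial=d/dz$. Hence
\begin{equation}\label{taylor}
Z_\bullet^T=Z^0_\bullet\circ e^{T\partial},\qquad\ker\partial^2=\h^0+z*\h^0 .
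\end{equation}

\begin{proof}[Proof of Theorem \ref{word}]
For $v=m+x$ put $y(v)=\sum_{k\ge1}(-x)^{k-1}y_{k,m}$. Let $\mathbf y(v_1,\dots,v_n)=y(v_1)\cdots y(v_n)$, and define moulds
\[
A=Z_*^0\circ\mathbf y,\qquad B=Z_\sh^0\circ\mathbf y .
\]
In both cases (H) and (N) we have $y(a)\diamond y(b)=E(a-b)(y(a)-y(b))$. So $A$ is a stuffle character.

Next we check that $\mathbf y\ed{\bu}\sh\mathbf y\ed{\bu'}=\mathbf y\ed{\bu\sh\bu'}$. For nonempty $\bu$, the series $P=\mathbf y\ed\bu$ satisfies $P(1+xe)=P^-e_m$. Here $P^-$ is the series for $\bu$ without its last edge, $m$ is the $S$-component of that edge, and $x$ is the formal component of $\|\bu\|$. Likewise $Q=\mathbf y\ed{\bu'}$ satisfies $Q(1+x'e)=Q^-e_{m'}$. The shuffle recursion gives
\[
(P\sh Q)\bigl(1+(x+x')e\bigr)=(P^-\sh Q)e_m+(P\sh Q^-)e_{m'} .
\]
The claim follows by induction. So $B$ is a shuffle character.

The maps $Z_*^0$ and $Z_\sh^0$ agree on $\h^0$. For $w\in\h^0$ we have $z*w-z\sh w\in\ker\partial=\h^0$, and Hoffman's relation gives
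\[
Z^0_\sh(z*w)=Z(z*w-z\sh w)=0=Z_*^0(z*w).
\]
By \eqref{taylor}, the two maps agree on $\ker\partial^2$.

We have $\partial\mathbf y(v_1,\dots,v_n)=\mathbf y(v_1,\dots,v_{n-1})$. So $\partial^2$ kills $y(v_1)$. For $n\ge2$ it also kills the differences of $\mathbf y(v_1,\dots,v_n)$ with respect to $v_{n-1}$ and to $v_n$. Thus the hypothesis of Theorem \ref{main} holds. Its conclusion is $Z_\sh^0=Z_*^0\circ C(\partial)$, where $C(Y)=\sum_{j\ge0} c_jY^j$. By \eqref{taylor},
\[
Z_\sh^T=C(d/dT)\circ Z_*^T .
\]

It remains to identify $C$. The concatenation power $z^n=e_0^n$ equals $z^{\sh n}/n!$, so $Z_\sh^0(z^n)=0$ for $n\ge1$. Hence $C(Y)\sum_nZ_*^0(z^n)Y^n=1$. Newton's identity in a quasi-shuffle algebra \cite{HI} states that
\[
\sum_{n\ge0}z^nY^n=\exp_*\Bigl(\sum_{k\ge1}\frac{(-1)^{k-1}}kz^{\diamond k}Y^k\Bigr).
\]
Applying $Z_*^0$ gives the stated formula for $\rho=C(d/dT)$.
\end{proof}

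The regularizations normalized by $y_{1,m}\mapsto T$ are obtained from ours by the translation $T\mapsto T+Z(z-y_{1,m})$, for either product. So all three comparison maps of \cite[Theorem 1.5]{LZ} have their analogues for every $Z$ as in Theorem \ref{word}.

\begin{proof}[Proof of Corollary \ref{ideal}]
Let $R'$ be the quotient of $(\h^0,*)$ by the ideal in question. The quotient map, extended $R'$-linearly, satisfies the hypotheses of Theorem \ref{word} over $R'$. For $w\in\h^0$ and $w'\in\h$ we get
\[
Z^T_\sh(w'*w)=\rho\bigl(Z_*^T(w')Z(w)\bigr)=Z_\sh^T(w')Z(w)=Z^T_\sh(w'\sh w).
\]
Now put $T=0$.
\end{proof}

\section{The theorem of Li and Zhao as a special case}\label{LZ}

Let $\mu\in\C$ with $\operatorname{Re}\mu>0$, and put $a_i=v_i/\mu$. For $M\in\Z_{\ge0}$ and $0<\tau<1$, define
\[
\mathcal A_M(a)=\sum_{0\le n_1\le\dots\le n_r\le M}\ \prod_{i=1}^r\frac1{n_i+a_i},\qquad
\mathcal B_\tau(a)=\sum_{0\le n_1\le\dots\le n_r}\tau^{n_r+a_r}\prod_{i=1}^r\frac1{n_i+a_i}.
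\]
Both are $1$ for $r=0$. They are meromorphic in $a=(a_1,\dots,a_r)\in\C^r$, with at most simple poles along $a_i\in\Z_{\le0}$. With $a^-=(a_1,\dots,a_{r-1})$ and $a_0=0$, we have
\begin{equation}\label{rec}
\mathcal A_M(a)=\sum_{n=0}^M\frac{\mathcal A_n(a^-)}{n+a_r},\qquad
\frac d{d\tau}\mathcal B_\tau(a)=\mathcal B_\tau(a^-)\frac{\tau^{a_r-a_{r-1}-1}}{1-\tau}.
\end{equation}
Multiplying sums shows that $\mathcal A_M$ is a stuffle character for $E(v)=\mu/v$. By \eqref{rec}, $\mathcal B_\tau$ is an iterated integral when all $\operatorname{Re}a_i>0$. It is therefore a shuffle character there, and everywhere by analytic continuation.

Note that $\mathcal A_M(1)=\sum_{n=1}^{M+1}1/n$ and $\mathcal B_\tau(1)=-\log(1-\tau)$. Induction on $r$ in \eqref{rec} gives polynomials $A^T(a)$ and $B^T(a)$ in $T$ such that
\[
\mathcal A_M(a)=A^{\mathcal A_M(1)}(a)+O(M^{-1/2}),\qquad \mathcal B_\tau(a)=B^{\mathcal B_\tau(1)}(a)+O\bigl((1-\tau)^{1/2}\bigr)
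\]
as $M\to\infty$ and $\tau\to1$. The same induction gives
\begin{equation}\label{dT}
\frac d{dT}A^T(a)=A^T(a^-),\qquad\frac d{dT}B^T(a)=B^T(a^-).
\end{equation}
The estimates are locally uniform in $a$ once the poles are cleared. So the coefficients of $A^T$ and $B^T$ are meromorphic, with the same possible poles. By uniqueness of these polynomials, $A^T$ is a stuffle character and $B^T$ is a shuffle character. Their Laurent expansions at the points $v\in\Q^r$ are moulds as in (H), with $R=\C$ and $S=\Q$.

We check the hypothesis of Theorem \ref{main}. Summation by parts gives
\[
\tau^{-a_r}\mathcal B_\tau(a)=(1-\tau)\sum_{M\ge0}\mathcal A_M(a)\tau^M ,
\]
and the factor $\tau^{-a_r}=1+O(1-\tau)$ does not affect the asymptotics. Suppose that a linear combination of the $A^T(a)$ equals $\alpha T+\beta$. The same combination of the $\mathcal A_M(a)$ is then $\alpha\mathcal A_M(1)+\beta+o(1)$. By Abel's theorem, that of the $\mathcal B_\tau(a)$ is $\alpha\mathcal B_\tau(1)+\beta+o(1)$. So that of the $B^T(a)$ is also $\alpha T+\beta$.

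By \eqref{dT}, this applies to $A^T(a_1)$. It also applies to the differences of $A^T(a)$ with respect to $a_{r-1}$ and to $a_r$, since their second derivatives in $T$ vanish. So Theorem \ref{main} applies to $A^0$ and $B^0$. Together with \eqref{dT}, it gives
\[
B^T=C(d/dT)\,A^T
\]
as an identity of meromorphic functions on $\C^r$.

To find $C$, take $a=(1,2,\dots,r)$. There $B^T=T^r/r!$, while
\[
\sum_{r\ge0}A^T(1,2,\dots,r)Y^r=e^{TY}\prod_{n\ge1}\Bigl(1+\frac Yn\Bigr)e^{-Y/n}=\frac{e^{TY}}{e^{\gamma Y}\Gamma(1+Y)} .
\]
Hence $C(Y)=e^{\gamma Y}\Gamma(1+Y)$, independently of $\mu$.

Finally, expand at $v_i=m_i+x_i$ with $m_i\in\Q_{>0}$, and take the coefficients of $\prod(-x_i)^{k_i-1}$. Then $A^T$ and $B^T$ give multiplicative extensions of the convergent $\mu$-multiple Hurwitz zeta values and of their quasi-admissible differences. By the uniqueness in \cite[Theorems 1.3 and 1.4]{LZ}, these are the two regularizations of Li and Zhao, up to translations of $T$. This proves \cite[Theorems 1.5 and 1.7]{LZ}.

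\end{document}
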